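\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}

\title{Compact Routing with Stretch Exactly $2k-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Erd\H{o}s girth conjecture, a labeled routing scheme with $\Ot(n^{1/k})$ words per vertex cannot have stretch below $2k-1$.
Chechik, Kadria, Lifshitz, and Roditty recently reached this bound with two relaxations: their stretch holds only in expectation, and their storage bound holds only on average over the vertices. They asked whether either relaxation can be removed.

We answer both questions positively, for every $k$ and in weighted undirected graphs.
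With $\Ot(n^{1/k})$ average storage, we obtain stretch $2k-1$ with deterministic routing, where their bound is $\approx2.47k$.
With $\Ot(n^{1/k})$ storage at every vertex, we obtain expected stretch $2k-1$, where their bound is $\approx3.07k$.

For $k=3,4,5$ we remove both relaxations together, and obtain deterministic stretch $5$, $7$, and $9$ with worst-case storage. None of our stretch bounds has an $\eps$ loss or an additive term.
\end{abstract}

\section{Introduction}

A \emph{labeled routing scheme} preprocesses a weighted undirected graph on $n$ vertices and gives every vertex a routing table and a short label.
A message starts at a source $u$ with the label of its destination $v$. Each vertex that it reaches selects an outgoing port from its own table, this label, and a short rewritable header.
The scheme has \emph{stretch} $\alpha$ if the length $\hat d(u,v)$ of the resulting walk is at most $\alpha\,d(u,v)$ for all $u,v$.
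If the source may flip coins, the scheme has \emph{expected stretch} $\alpha$ when $\EE[\hat d(u,v)]\le\alpha\,d(u,v)$ for all $u,v$, with the tables and labels fixed.
Storage is measured by the largest table (\emph{worst-case storage}) or by the mean table size (\emph{average storage}).

The Erd\H{o}s girth conjecture implies that $\Ot(n^{1/k})$ average storage and short labels force stretch at least $2k-1$~\cite{TZ01,Zin22}, even in expectation~\cite[Section~2]{CKLR26}.\footnote{$\Ot(\cdot)$ hides a fixed power of $\log n$, independent of $k$.}
Distance oracles attain this trade-off~\cite{TZ05}. For routing, Thorup and Zwick~\cite{TZ01} attained it only after a handshake between the endpoints, and obtained stretch $4k-5$ without one.
After a sequence of improvements~\cite{Che13,RT15,KR25}, Chechik, Kadria, Lifshitz, and Roditty~\cite[Theorem~1]{CKLR26} obtained \emph{expected} stretch $2k-1$ with $\Ot(n^{1/k})$ \emph{average} storage.
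We strengthen their theorem in both of the directions that they leave open. Table~\ref{tab} compares the results.

\subsection{Deterministic routing with average storage}
Our first result shows that the coins are unnecessary. It resolves Problem~1 of~\cite{CKLR26}.

\begin{theorem}\label{T-det}
For every integer $k\ge2$, weighted undirected graphs admit a labeled routing scheme with deterministic routing and stretch $2k-1$, whose tables have $\Ot(n^{1/k})$ words on average. Labels have $\Ot(k)$ words and headers have $\Ot(1)$ words.
Moreover, all but $n^{1-1/k}$ of the tables have $\Ot(n^{1/k})$ words, and the others have $\Ot(n^{2/k})$ words.
\end{theorem}

\subsection{Randomized routing with worst-case storage}
Our second result keeps the coins and bounds every table. It resolves Problem~2 of~\cite{CKLR26}. The leading coefficient there is $8/3$ even in unweighted graphs.

\begin{theorem}\label{T-rand}
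For every integer $k\ge2$, weighted undirected graphs admit a labeled routing scheme with expected stretch $2k-1$ in which every table has $\Ot(n^{1/k})$ words. Labels have $\Ot(k)$ words and headers have $\Ot(1)$ words. For every outcome of the coins, the stretch is at most $2k+4$.
\end{theorem}

\subsection{Deterministic routing with worst-case storage}
In the classical model, with neither relaxation, the scheme of~\cite{TZ01} has stretch $2k-1$ for $k=2$. For $k=3,4,5$, Roditty and Tov~\cite{RT15} obtained stretch $5+\eps$, $9+\eps$, and $13+\eps$. We settle these three cases.

\begin{theorem}\label{T-small}
For $k\in\{3,4,5\}$, weighted undirected graphs admit a labeled routing scheme with deterministic routing and stretch $2k-1$ in which every table has $\Ot(n^{1/k})$ words. Labels and headers have $\Ot(1)$ words.
\end{theorem}

We do not prove this statement for $k\ge6$. Section~\ref{S-disc} identifies the missing step.

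\begin{table}[t]
\centering\small
\begin{tabular}{@{}llll@{}}
\hline
Stretch & Routing & $\Ot(n^{1/k})$ storage & Reference\\
\hline
$\approx2.64k$ & deterministic & average & \cite{KR25}\\
$\approx2.47k-1.47$ & deterministic & average & \cite{CKLR26}\\
$2k-1$ & randomized & average & \cite{CKLR26}\\
$2k-1$ & deterministic & average & Theorem~\ref{T-det}\\
\hline
$4k-5$ & deterministic & worst-case & \cite{TZ01}\\
$4k-7+\eps$, $k\ge3$ & deterministic & worst-case & \cite{RT15}\\
$\approx(1+\eps)3.42k+O(1)$ & deterministic & worst-case & \cite{CKLR26}\\
$\approx(1+\eps)3.07k+O(1)$ & randomized & worst-case & \cite{CKLR26}\\
$2k-1$ & randomized & worst-case & Theorem~\ref{T-rand}\\
$2k-1$, $k=3,4,5$ & deterministic & worst-case & Theorem~\ref{T-small}\\
\hline
\end{tabular}
\caption{Labeled routing in graphs with polynomially bounded weights, for constant $\eps>0$. The stretch of randomized routing is expected stretch.}
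\label{tab}
\end{table}

\subsection{Related work}
We use the sampling hierarchy, the center sets, and the tree routing of Thorup and Zwick~\cite{TZ01,TZ05}.
Our starting point is the $(5+\eps)$-stretch scheme of Roditty and Tov~\cite{RT15}. There, the source visits a nearby vertex that has the color of the destination's pivot, and this vertex stores a short description of a nearly shortest path to the pivot. The coloring is due to Abraham et al.~\cite{AGMNT08}, and our path descriptions adapt those of~\cite{RT15}.
The idea of attempting a route and learning a lower bound on the distance from its failure appears in~\cite{Che13,KR25,CKLR26}.
Randomly shifted guesses are standard in online search, and are used for name-independent routing in~\cite{CKLR26}.

Our new ingredient is to select the visited vertex by its distance minus a potential. This permits a hierarchy with half as many levels, and it also creates the slack that pays for the error in the path descriptions.

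\subsection{Organization}
Section~\ref{S-prel} fixes notation and Section~\ref{S-over} explains the ideas.
Section~\ref{S-frame} builds the framework shared by all the schemes.
Sections~\ref{S-det}, \ref{S-rand}, and~\ref{S-small} prove the three theorems, and Section~\ref{S-disc} states the remaining problem.

\section{Preliminaries}\label{S-prel}

We work in the model of~\cite{CKLR26}. The graph $G=(V,E)$ is connected, its ports are fixed in advance, a word has $O(\log n)$ bits, and local computation is free. Edge weights are positive integers bounded by a polynomial in $n$.\footnote{Except in Section~\ref{S-five}, we use this bound only to fit a distance into $O(1)$ words.}
We fix shortest paths $P(x,y)$ that are closed under subpaths and reversal. Ties between vertices are broken by identifier.
Random choices made in preprocessing succeed with high probability, and we fix a successful outcome.

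The case $k=2$ is covered by~\cite{TZ01}, and a value $k>\log_2n$ can be replaced by $\lfloor\log_2n\rfloor$. So let $3\le k\le\log_2n$. Polynomial factors in $k$ are then absorbed by $\Ot(\cdot)$. Write
\[
k=2t+2+b\quad(b\in\{0,1\}),\qquad s=\lceil n^{1/k}\rceil,\qquad \mu=\frac1{\max\{t,1\}},\qquad \lambda=1+\mu .
\]
Note that $1+2/\mu\le k$. Let $K=\lceil cs\ln n\rceil$ for a large absolute constant $c$. We assume $n>2K$, since otherwise full routing tables are small enough.

A \emph{potential} is a function $\phi:V\to\mathbb R$ with $|\phi(x)-\phi(y)|\le d(x,y)$ for all $x,y$.
We use two known results.

\begin{lemma}[Tree routing~\cite{FG01,TZ01}]\label{L-tree}
The vertices of a subtree of $G$ can be given tree labels of $\Ot(1)$ words, so that the labels of $x$ and $y$ determine the first port on the tree path from $x$ to $y$.
\end{lemma}

\begin{lemma}[{Centers~\cite[Theorem~3.1]{TZ01}}]\label{L-center}
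For every integer $1\le q\le n$, there is a nonempty set $Z$ of $O(q\log n)$ vertices such that $|\{v\mid d(u,v)<d(v,Z)\}|\le4n/q$ for every $u\in V$.
\end{lemma}

\subsection{Bunches and clusters}
One level of our hierarchy corresponds to two levels of the usual one.
Given sets $S_0\supseteq\dots\supseteq S_t\ne\emptyset$ and $S_{t+1}=\emptyset$, let $h_a(x)=d(x,S_a)$ be the \emph{height} of $x$ at level $a$, with $h_{t+1}\equiv\infty$. For $a\le t$, the function $h_a$ is a potential, and the \emph{pivot} $p_a(x)$ is the vertex of $S_a$ nearest to $x$. Let
\[
B_a(x)=\{w\in S_a\mid d(x,w)<h_{a+1}(x)\},\qquad C_a(x)=\{v\in V\mid d(x,v)<h_a(v)\}.
\]

\begin{lemma}\label{L-hier}
The sets can be chosen so that, for every $x\in V$,
\begin{enumerate}
\item[(i)] $|B_a(x)|=\Ot(s^2)$ for $0\le a\le t$, and in particular $|S_t|=\Ot(s^2)$;
\item[(ii)] $|C_0(x)|\le4s$ and $|C_t(x)|\le4s^{k-2}$;
\item[(iii)] $S_0$ contains one of the $2K$ vertices nearest to $x$, and $S_0=V$ if $b=0$.
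\end{enumerate}
\end{lemma}
\begin{proof}
Take $Z$ and $Z'$ from Lemma~\ref{L-center}, with $q=\lceil n/s\rceil$ and $q=\lceil n/s^{k-2}\rceil\le s^2$ respectively.
Let $S_0$ consist of $Z\cup Z'$ and a random sample of $V$ at rate $s^{-b}$. For $a<t$, let $S_{a+1}$ consist of $Z'$ and a random sample of $S_a$ at rate $s^{-2}$.
Then (ii) holds because $Z\subseteq S_0$ and $Z'\subseteq S_t$, and (iii) holds with high probability.

For $a<t$, list $S_a$ by distance from $x$. With high probability, only $O(s^2\log n)$ entries precede the first sampled one, and these contain $B_a(x)$.
Finally, $|S_0|=\Ot(s^{k-b})$, so Chernoff's bound gives $|S_t|=\Ot(s^{k-b-2t})=\Ot(s^2)$.
\end{proof}

\section{Overview}\label{S-over}

\paragraph{Helpers.}
The source $u$ cannot store a bunch of size $s^2$, but it can send the message to any of about $s$ nearby \emph{helpers}. Either one of them has a large table, or they divide the pivots among themselves by color.

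Let $d=d(u,v)$, and suppose first that a helper $x$ has $d(u,x)\le d$ and the same heights as $v$. If $p_a(v)\notin B_a(x)$, then
\[
h_{a+1}(v)=h_{a+1}(x)\le d(x,p_a(v))\le h_a(v)+2d.
\]
We can arrange that $h_0(v)\le bd$. Thus $x$ knows a pivot of $v$ at height at most $(2t+b)d=(k-2)d$. The route from $u$ through $x$ and this pivot to $v$ has length at most $3d+2(k-2)d=(2k-1)d$.

\paragraph{Biased balls.}
There may be no helper with the heights of $v$. We instead rank the candidates for level $a$ by $\lambda\,d(u,x)-h_{a+1}(x)$. If $v$ is among the best candidates, then $u$ stores a shortest path to it. Otherwise every stored candidate ranks ahead of $v$. A stored candidate that is lower than $v$ is then correspondingly closer to $u$, and our choice of $\lambda$ makes the two effects cancel. We truncate the height so that no helper is much farther from $u$ than $v$ is.

\paragraph{Avoiding an $\eps$ loss.}
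A helper can store only a short description of a path, which may add a small relative error to its length. The biased balls give the source a lower bound $m\le d$. We show that all of $P(u,v)$, except for a suffix of length $k(d-m)$, has an exact short description. The error is therefore proportional to $d-m$ rather than to $d$, and the stretch analysis has slack proportional to $d-m$.

\paragraph{Choosing the level.}
The source tries levels at which the height of $v$ jumps. Each failure shows that $d$ is noticeably larger than $m$, and this pays for the wasted trip. The exception is the last attempt, where the jump may be barely above $2m$. If its helper also knows the top pivot of $v$, the message never has to return, and the scheme is deterministic. Otherwise we make the last attempt with a suitable probability.

\section{The routing framework}\label{S-frame}

\subsection{Preprocessing}

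\paragraph{Biased balls.}
For a potential $\phi$, the \emph{score} of $x$ at $u$ is $\lambda\,d(u,x)-\phi(x)$. The \emph{ball} $N_\phi(u)$ consists of the $2K$ vertices of smallest score. Its \emph{near half} consists of its $K$ vertices nearest to $u$, and the rest is its \emph{far half}.
We call $N(u)=N_0(u)$ the \emph{plain ball}, and write $\rho(u)>0$ for the largest distance from $u$ to a vertex in it. Note that $\rho$ is a potential.

\begin{lemma}\label{L-ball}
Let $\phi$ be a potential. Then $u\in N_\phi(u)$, and every $x\in N_\phi(u)$ satisfies
\begin{enumerate}
\item[(i)] $x\in N_\phi(z)$ for every vertex $z$ of $P(u,x)$;
\item[(ii)] $d(u,x)\le(1+2/\mu)\rho(u)\le k\rho(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The score of any $y$ at $u$ lies between $\mu\,d(u,y)-\phi(u)$ and $(2+\mu)d(u,y)-\phi(u)$. Hence $u$ has the smallest score. Also, the $2K$ vertices of $N(u)$ have score at most $(2+\mu)\rho(u)-\phi(u)$. So does $x$, which gives (ii).

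For (i), moving from $u$ to $z$ lowers the score of $x$ by exactly $\lambda\,d(u,z)$, and lowers no score by more. Every vertex that precedes $x$ at $z$ therefore precedes it at $u$.
\end{proof}

Let $\delta(u)$ be the largest number of the form $2^i$, $i\in\mathbb Z$, that is at most $\rho(u)/k$. Define
\[
\Phi(u)=\{0\}\cup\bigl\{\min\{h_a,H\}\bigm|1\le a\le t,\ H\in\delta(u)\mathbb Z\bigr\},
\qquad
\NN(u)=\bigcup_{\phi\in\Phi(u)}N_\phi(u).
\]
The sets $N_\phi(u)$ with $\phi\in\Phi(u)$ are the \emph{balls of $u$}.

\paragraph{Trees.}
Let $T(x)$ be the union of the paths $P(u,x)$ with $x\in\NN(u)$. For $w\in S_a$, let $T_a(w)$ be the union of the paths $P(v,w)$ with $p_a(v)=w$. These are shortest-path trees, and we apply Lemma~\ref{L-tree} to each of them.

\begin{lemma}\label{L-count}
Every vertex has $O(k^3)$ distinct balls and lies in $\Ot(s)$ of these trees.
\end{lemma}
\begin{proof}
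Fix a vertex $z$ and a level $a$. By Lemma~\ref{L-ball}(ii), two potentials whose difference is constant within distance $k\rho(z)$ of $z$ define the same ball at $z$. In this region, $\min\{h_a,H\}$ equals $h_a$ if $H\ge h_a(z)+k\rho(z)$, and is constant if $H\le h_a(z)-k\rho(z)$. Hence, for any $\delta>0$, the values $H\in\delta\mathbb Z$ give $O(1+k\rho(z)/\delta)$ distinct balls at $z$. Taking $\delta=\delta(z)$ and summing over $a$ proves the first claim.

Suppose that $z$ lies in $T(x)$, say on $P(u,x)$ with $x\in N_\phi(u)$ and $\phi\in\Phi(u)$. Lemma~\ref{L-ball} gives $x\in N_\phi(z)$ and $\rho(z)\le(k+1)\rho(u)$. Let $\delta'$ be the largest power of two that is at most $\rho(z)/(2k(k+1))$. Then $\delta(u)>\rho(u)/(2k)\ge\delta'$, so $\delta(u)\mathbb Z\subseteq\delta'\mathbb Z$. Since $\delta'$ depends only on $z$, the count above puts $x$ in one of $O(k^4)$ fixed balls at $z$. Thus $z$ lies in $O(k^4K)$ trees $T(x)$.

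Finally, all vertices of $T_a(w)$ have pivot $w$, so $z$ lies in one such tree per level.
\end{proof}

\paragraph{Directories.}
A \emph{link} is an edge of $G$ or a path in one of our trees, traversed in either direction. It is specified by a port, or by the name of the tree and the tree label of its last vertex. A \emph{leg} is a walk made of at most $16k^2+4$ links. A leg fits in a header, and a message that carries it can follow it.

\begin{definition}
A \emph{directory} is a triple $(w,X,R)$. Here $w$ is a vertex, $X$ is a set of \emph{servers} that meets every plain ball, and $R$ is a potential or the constant $\infty$. A server $x$ is a \emph{holder} if $d(x,w)<R(x)$.

For a holder $x$, let $d^*(x)$ be the minimum length of a walk from $x$ to $w$ that is a concatenation of legs, each starting at a holder. It is $\infty$ if there is no such walk. A \emph{lookup} at a server $x$ \emph{succeeds} if $x$ is a holder and $d^*(x)<R(x)$, and \emph{fails} otherwise.
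\end{definition}

Each holder stores a \emph{record} of $\Ot(1)$ words. It contains the name of the directory, the outcome of the lookup and, if $0<d^*(x)<\infty$, the first nonempty leg of an optimal walk. Other servers store nothing.
After a successful lookup at $x$, the message follows the stored leg, reads the record at its end, and repeats. Each leg decreases $d^*$ by its length, so the message reaches $w$ after a walk of length $d^*(x)$.

An \emph{assignment} specifies, for every level $a\le t$ and every $w\in S_a$, a set $X(a,w)$ that meets both halves of every ball of every vertex. Whether $x\in X(a,p_a(v))$ must be decidable from an $O(1)$-word \emph{tag} of $x$ and $O(k)$ words in the label of $v$. Given an assignment, we build the directories
\[
\bigl(w,\ X(a,w),\ h_{a+1}\bigr)\qquad(0\le a\le t,\ w\in S_a).
\]
Thus $x$ stores a record for $(a,w)$ exactly when $x\in X(a,w)$ and $w\in B_a(x)$. Each of our schemes uses its own assignment.

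\paragraph{Tables and labels.}
Besides its records, a vertex $u$ stores:
\begin{itemize}
\item its tree label in every tree that contains it;
\item for every $x\in\NN(u)$, the identifier, heights, and tag of $x$, the distance $d(u,x)$, and the tree label of $x$ in $T(x)$;
\item for every $v\in C_0(u)$, the identifier of $v$ and its tree label in $T(u)$.
\end{itemize}
The last item is well defined, since $d(u,v)<h_0(v)\le\rho(v)$ implies $u\in N(v)$. By Lemmas~\ref{L-hier} and~\ref{L-count}, these items take $\Ot(s)$ words. From them, $u$ can reconstruct all of its balls.

The label of $v$ contains its identifier, the words required by the assignment and, for every level $a\le t$, the values $h_a(v)$ and $p_a(v)$ and the tree label of $v$ in $T_a(p_a(v))$. It has $\Ot(k)$ words.

\subsection{A lower bound on the distance}

Fix a source $u$ and a destination $v\ne u$, and write
\[
d=d(u,v),\qquad y_a=h_a(v),\qquad g_a=y_{a+1}-y_a\quad(0\le a<t).
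\]
We call $g_a$ the \emph{gap} of level $a$.
If $v\in\NN(u)$ or $v\in C_0(u)$, the source routes along a shortest path, in $T(v)$ or $T(u)$ respectively. From now on, assume that neither holds. In particular,
\begin{equation}\label{e-y0}
y_0\le bd.
\end{equation}

For $a<t$, let $H_a$ be the smallest multiple of $\delta(u)$ that is at least $y_{a+1}$, and let $\phi_a=\min\{h_{a+1},H_a\}$. Put $F=\{0,\phi_0,\dots,\phi_{t-1}\}\subseteq\Phi(u)$. The source computes
\[
m=\max_{\phi\in F}\ \max_{x\in N_\phi(u)}\left(d(u,x)+\frac{\phi(v)-\phi(x)}{\lambda}\right).
\]
By definition,
\begin{equation}\label{e-m}
\phi(v)-\phi(x)\le\lambda\bigl(m-d(u,x)\bigr)\qquad(\phi\in F,\ x\in N_\phi(u)).
\end{equation}
All the arguments below remain valid if further potentials from $\Phi(u)$ are added to $F$.

\begin{lemma}\label{L-tail}
We have $\rho(u)\le m\le d$. Moreover, $P(u,v)$ has a vertex $z$ such that $P(u,z)$ consists of at most two links and $d(z,v)\le k(d-m)$.
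\end{lemma}
\begin{proof}
The zero potential gives $m\ge\rho(u)$. Let $\phi$ attain the maximum defining $m$. The largest score in $N_\phi(u)$ is then $\lambda m-\phi(v)$.
Since $v\notin\NN(u)$, there is a first vertex $z$ of $P(u,v)$ outside $N_\phi(u)$. Its predecessor $z'$ is in the ball, so $P(u,z)$ is a path in $T(z')$ followed by an edge. Put $\ell=d(z,v)$. Comparing scores gives
\[
\lambda m-\phi(v)\le\lambda(d-\ell)-\phi(z)\le\lambda d-\phi(v)-\mu\ell .
\]
Hence $0\le\ell\le(1+1/\mu)(d-m)$, which proves both remaining claims.
\end{proof}

\subsection{The guarantee of a lookup}

The following quantity is used only in the analysis:
\[
D=d+\frac{d-m}{4t+2}.
\]

\begin{lemma}\label{L-lookup}
Let $(w,X,R)$ be a directory such that $w=v$ or $P(v,w)$ is a link. Let $x\in X\cap\NN(u)$, and put $\Lambda=d(u,x)+D+d(v,w)$. If the lookup at $x$ succeeds, then $d^*(x)\le\Lambda$. If it fails, then $R(x)\le\Lambda$.
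\end{lemma}
\begin{proof}
Both statements are immediate when $R(x)\le\Lambda$. Assume that $R(x)>\Lambda$. It suffices to show that $x$ is a holder with $d^*(x)\le\Lambda$, since the lookup then succeeds.

Take $z$ from Lemma~\ref{L-tail}, and cut $P(z,v)$ into pieces as follows. Start with $z_0=z$. While $z_j\ne v$, let $z_{j+1}$ be the first later vertex outside $N(z_j)$, or $v$ if there is none. Every piece consists of at most two links. Every piece $P(z_j,z_{j+1})$ other than the last has length at least $\rho(z_j)$.

Let $q=4k^2$. Group the pieces other than the last into consecutive blocks of $q$, leaving fewer than $q$ of them at the end. In each block, choose a shortest piece. At its first vertex $z_j$, insert a round trip to a server in $N(z_j)$, using one link in each direction. The round trip has length at most $2\rho(z_j)$, which is at most $2/q$ times the length of the block. The total inserted length is at most
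\[
\frac2q\,d(z,v)\le\frac{d-m}{2k}\le D-d .
\]

Consider the walk that follows $P(x,u)$, then $P(u,v)$ with these round trips, and then $P(v,w)$. Its length is at most $\Lambda$. Cut it at the inserted servers. Each part contains at most $2q$ pieces and at most four other links, so it is a leg. If a part starts at the server $x'$, possibly $x'=x$, then
\[
d(x,x')+d(x',w)\le\Lambda<R(x)\le R(x')+d(x,x').
\]
So $x'$ is a holder, and the walk shows that $d^*(x)\le\Lambda$.
\end{proof}

A \emph{level-$a$ lookup} is a lookup in the directory of $(a,p_a(v))$. On success, the message goes to $p_a(v)$ and then to $v$ in $T_a(p_a(v))$. Since $h_{t+1}\equiv\infty$, Lemma~\ref{L-lookup} shows that a level-$t$ lookup succeeds at every server in $\NN(u)$.

The source selects one \emph{helper} $x_a\in X(a,p_a(v))$ per level. For $a<t$, it takes $x_a$ from the far half of $N_{\phi_a}(u)$. It takes $x_t$ from the near half of $N(u)$. Write $r_a=d(u,x_a)$.

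\begin{lemma}\label{L-helper}
We have $r_t\le m$. For $a<t$, we have $r_t\le r_a\le(1+\mu/2)m$, and if the level-$a$ lookup at $x_a$ fails, then
\[
g_a\le D+m+\mu(m-r_a).
\]
\end{lemma}
\begin{proof}
First, $r_t\le\rho(u)\le m$. The helper $x_t$ is among the $K$ vertices nearest to $u$, and at least $K$ vertices are no farther from $u$ than $x_a$. Thus $r_t\le r_a$.

Next, $\phi_a(v)=y_{a+1}$ and $\phi_a(x_a)\le H_a\le y_{a+1}+m/k$. So~\eqref{e-m} gives $r_a\le m+m/k\le(1+\mu/2)m$.

On failure, Lemma~\ref{L-lookup} gives $\phi_a(x_a)\le h_{a+1}(x_a)\le r_a+D+y_a$. By~\eqref{e-m},
\[
y_{a+1}\le r_a+D+y_a+(1+\mu)(m-r_a)=y_a+D+m+\mu(m-r_a).\qedhere
\]
\end{proof}

\subsection{The cost of a route}\label{S-cost}

In a \emph{visit} at level $a$, the message goes to $x_a$ in $T(x_a)$ and makes the level-$a$ lookup. On failure, it returns to $u$ in the same tree, using the tree label of $u$ carried in the header.

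From now on, we divide all distances by $m$, which the source knows. Thus $m=1$, and we write $D=1+\xi$ with $\xi\ge0$. A failed lookup at level $a<t$ at $x_a$ implies
\begin{equation}\label{e-fail}
g_a\le2+\xi+\mu(1-r_a).
\end{equation}

Suppose that the message makes some failed visits, goes to a vertex $x\in\NN(u)$, and is delivered by a level-$a$ lookup at $x$. Its \emph{final cost} is $d(u,x)+\sum_{i<a}g_i$. Its \emph{cost} is the final cost plus the sum of $r_i$ over the failed visits.

\begin{lemma}\label{L-cost}
Let $\Gamma=2t+1+(2t+\frac12)\xi$. Then $\hat d(u,v)\le(2k-1)d+2(\mathrm{cost}-\Gamma)$.
\end{lemma}
\begin{proof}
A failed visit at level $i$ has length $2r_i$. By Lemma~\ref{L-lookup}, the rest of the route has length at most $2d(u,x)+D+2y_a$. Therefore $\hat d(u,v)\le D+2y_0+2\,\mathrm{cost}$.
The definition of $D$ gives $(4t+2)\xi=(4t+3)(d-1)$, and so
\[
D+2\Gamma=4t+3+(4t+2)\xi=(4t+3)d.
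\]
Now use~\eqref{e-y0} and $4t+3+2b=2k-1$.
\end{proof}

For $k=3$ we have $t=0$. The source then makes the single visit at level $0$, which succeeds with cost $r_0\le1\le\Gamma$. This gives deterministic stretch $5$ for any assignment. The routing procedures of the next two sections are for $t\ge1$, where $\mu=1/t$.

Both procedures run in rounds, and the level visited is nondecreasing in the round. Repeating a failed visit is pointless, and we omit such repetitions; the analysis charges for them anyway. At most $t+1$ trips to helpers remain, and the source lists them in the header in advance. Together with the current leg and the return label, this takes $\Ot(1)$ words.

\section{Deterministic routing with average storage}\label{S-det}

An assignment is \emph{nested} if $X(a,p_a(v))\subseteq X(t,p_t(v))$ for all $a$ and $v$. In a nested assignment, every helper can also make the level-$t$ lookup.

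\begin{lemma}\label{L-nested}
Every nested assignment supports deterministic routing with stretch $2k-1$.
\end{lemma}

\paragraph{Routing.}
For $j=0,1,2,\dots$, let $\gamma_j=2+(j+2)\mu$. Round $j$ is as follows.
\begin{enumerate}
\item If some gap exceeds $\gamma_j$, visit the first level $a$ with $g_a>\gamma_j$. On failure, go to the next round.
\item Otherwise, choose a level $a<t$ with the largest gap, go to $x_a$, and make the level-$a$ lookup. On failure, stay at $x_a$ and make the level-$t$ lookup there.
\end{enumerate}
Step~2 applies once $j$ is large enough, and it always delivers the message.

\begin{proof}[Proof of Lemma~\ref{L-nested}]
By Section~\ref{S-cost}, we may assume $t\ge1$. Let $j$ be the round in which the message is delivered. If $j\ge1$, the visit of round $j-1$ failed, so~\eqref{e-fail} gives $2+(j+1)\mu<2+\xi+\mu$. Hence $j\le t\xi$, and this also holds for $j=0$. By Lemma~\ref{L-helper}, the failed visits contribute at most
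\[
j(1+\mu/2)\le(t+\tfrac12)\xi .
\]

It remains to bound the final cost by $2t+1+t\xi$. Suppose that a lookup at a level $a<t$ succeeds. There are at most $t-1$ gaps below $a$, each at most $\gamma_j$. So the final cost is at most
\[
1+\frac\mu2+(t-1)\bigl(2+(j+2)\mu\bigr)=2t+1-\frac{3\mu}2+(1-\mu)j\le2t+1+t\xi .
\]
Otherwise, the lookup at a level $a$ of largest gap fails in Step~2, and the level-$t$ lookup is made at $x_a$. By~\eqref{e-fail}, the final cost is at most
\[
r_a+tg_a\le r_a+t(2+\xi)+(1-r_a)=2t+1+t\xi .
\]
The cost is thus at most $\Gamma$, and Lemma~\ref{L-cost} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-det}]
Give each vertex $x$ an independent uniform color $\chi(x)\in\{1,\dots,s\}$, which serves as its tag. There are $O(k^3n)$ half-balls, each of size $K$. With high probability, every one of them contains every color.

Let $X$ be the smallest color class, and set $X(a,w)=X$ for all $a$ and $w$. This assignment is nested, so Lemma~\ref{L-nested} gives the stretch. Only the $|X|\le n/s$ vertices of $X$ store records. By Lemma~\ref{L-hier}(i), each of them stores $\Ot(s^2)$ records. The total storage is $\Ot(ns)$.
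\end{proof}

\section{Randomized routing with worst-case storage}\label{S-rand}

\begin{lemma}\label{L-random}
Every assignment supports randomized routing with expected stretch $2k-1$, in which the stretch never exceeds $2k+4$.
\end{lemma}

\paragraph{Routing.}
For $a<t$, define the \emph{excess} of level $a$ as
\[
e_a=g_a-2-\mu(1-r_t).
\]
The source draws $U$ uniformly from $[0,1)$ and sets $\theta_j=(j+U)\mu$ for $j=0,1,2,\dots$\footnote{The route depends only on comparisons of $U$ with finitely many rationals, so it can be sampled exactly from random bits.}
In round $j$, it visits the first level $a<t$ with $e_a>\theta_j$. If there is no such level, it visits level $t$. It stops at the first success.

\begin{proof}[Proof of Lemma~\ref{L-random}]
Again we may assume $t\ge1$. Let $J$ be the first index with $\theta_J\ge\xi$, and write $\theta_J=\xi+\mu Y$. Then $Y=J+U-t\xi$ is the fractional part of $U-t\xi$, so it is uniform in $[0,1)$. It follows that $\EE[J]=t\xi$ and $J\le t\xi+1$.

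Since $r_a\ge r_t$, inequality~\eqref{e-fail} shows that a visit at level $a<t$ can fail only if $e_a\le\xi$. The message is therefore delivered in some round $j\le J$. The failed visits contribute at most $(1+\mu/2)J$, whose expectation is $(t+\frac12)\xi$.

Write the final cost as $2t+1+t\xi+\Delta$. We show that $\EE[\Delta]\le0$. Let $\pi=t(\max_ae_a-\xi)$, which does not depend on $U$. There are two cases.
\begin{itemize}
\item The successful level is some $a<t$. Every gap below it is at most $2+\mu+\theta_J$. The final cost is at most
\[
1+\frac\mu2+(t-1)(2+\mu+\theta_J)\le2t+t\theta_J ,
\]
so $\Delta\le Y-1$.
\item The successful level is $t$. This requires $\max_ae_a\le\theta_J$, that is, $\pi\le Y$. The final cost is $r_t+\sum_{a<t}g_a=2t+1+\sum_{a<t}e_a$, so $\Delta\le\pi$.
\end{itemize}
If $\pi\le0$ or $\pi\ge1$, then $\Delta\le0$ always. If $0<\pi<1$, then $\Delta\le\pi-1$ when $Y<\pi$, and $\Delta\le\pi$ otherwise. Hence
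\[
\EE[\Delta]\le\pi(\pi-1)+(1-\pi)\pi=0 .
\]
The expected cost is at most $\Gamma$, and Lemma~\ref{L-cost} gives the expected stretch.

For every outcome we have $\Delta\le1$ and $J\le t\xi+1$. So the cost is at most $\Gamma+\frac52$, and $\hat d(u,v)\le(2k-1)d+5\le(2k+4)d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-rand}]
Color the vertices at random as before, and use the \emph{color assignment}
\[
X(a,w)=\{x\mid\chi(x)=\chi(w)\}.
\]
The label of $v$ includes the colors of its pivots. A vertex $x$ stores a record for $(a,w)$ only if $w\in B_a(x)$ and $\chi(w)=\chi(x)$. By Lemma~\ref{L-hier}(i) and Chernoff's bound, with high probability every vertex stores $\Ot(s)$ records. Lemma~\ref{L-random} gives the stretch.
\end{proof}

\section{Deterministic routing with worst-case storage}\label{S-small}

We now prove Theorem~\ref{T-small}. For $k=3$, use the color assignment and the single visit of Section~\ref{S-cost}.
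For $k=4$ and $k=5$ we have $t=1$. We use that a directory whose target is the destination itself can share its servers with the directory of the destination's top pivot.

\begin{lemma}\label{L-interval}
Suppose that every vertex $x$ is given a set $Q(x)$ of $\Ot(s^2)$ vertices. There is a linear order on $V$, and an interval $I(x)$ of this order for every $x$, such that
\begin{enumerate}
\item[(i)] $|I(x)\cap Q(x)|=\Ot(s)$ and $|p_t(I(x))|=\Ot(s)$ for every $x$;
\item[(ii)] for every $v$, the set $X(v)=\{x\mid v\in I(x)\}$ meets both halves of every ball of every vertex.
\end{enumerate}
\end{lemma}
\begin{proof}
Order $V$ so that the vertices with the same pivot $p_t$ form a consecutive run. For a vertex $x$, mark the vertices of $Q(x)$ and the first vertex of each run. There are $\Ot(s^2)$ marks. Partition the order into $s$ intervals with $\Ot(s)$ marks each, and let $I(x)$ be a uniformly random one of them, independently for each $x$. This gives (i).
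For a fixed $v$, the events $v\in I(x)$ are independent and have probability $1/s$. A union bound over the vertices $v$ and the half-balls gives (ii).
\end{proof}

The endpoints of $I(x)$ go into the tag of $x$. The position of $v$ and the endpoints of its run go into the label of $v$. For both values of $k$, we set
\[
X(1,w)=\{x\mid w\in p_1(I(x))\}.
\]
Every vertex then stores $\Ot(s)$ level-$1$ records, and $X(v)\subseteq X(1,p_1(v))$ for every $v$. In particular, $X(1,w)$ contains $X(w)$, so it meets every half-ball.

\subsection{Stretch $7$}
For $k=4$ we have $S_0=V$ and $p_0(v)=v$. Apply Lemma~\ref{L-interval} with $Q(x)=B_0(x)$, and set $X(0,v)=X(v)$. This assignment is nested, and every vertex stores $\Ot(s)$ records. Lemma~\ref{L-nested} gives stretch $7$.

\subsection{Stretch $9$}\label{S-five}
For $k=5$ we have $t=b=\mu=1$ and $\lambda=2$. Write $h=h_1$. When the gap is small, we replace the level-$0$ lookup by two tests. The source makes one of them by itself, and the other is a lookup of $v$.

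\paragraph{Preprocessing.}
A \emph{scale} is $0$ or one of the numbers $1,\frac54,(\frac54)^2,\dots$, up to the first that exceeds the diameter. There are $O(\log n)$ scales. For a scale $H$, let $h^H=\min\{h,H\}$. Let $W$ consist of one arbitrary vertex and a random sample of $V$ at rate $s^{-2}$. Define
\[
\psi_H(x)=\max_{w\in W}\bigl(h^H(w)-d(x,w)\bigr),
\qquad
Q(x)=\bigcup_H\bigl\{y\bigm|h^H(y)-d(x,y)>\psi_H(x)\bigr\}.
\]
Each $\psi_H$ is a potential. List the vertices $y$ by decreasing $h^H(y)-d(x,y)$. The set for $H$ in the union precedes the first vertex of $W$ in this list, so $|Q(x)|=\Ot(s^2)$ with high probability. By Lemma~\ref{L-hier}(ii), we also have $|W\cap C_1(x)|=\Ot(s)$ with high probability.

We make three additions to the framework.
\begin{enumerate}
\item Add all the potentials $-\psi_H$ to every family $\Phi(u)$, and let $u$ store their values on $\NN(u)$. By Lemma~\ref{L-ball}(i), each scale puts a vertex in at most $2K$ further trees $T(x)$.
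\item For $w\in W$, build the shortest-path tree $T'(w)$ rooted at $w$ on $\{x\mid d(x,w)<h(w)\}$, with its tree labels. A vertex $x$ lies in $|W\cap C_1(x)|=\Ot(s)$ of these trees.
\item Apply Lemma~\ref{L-interval} to the sets $Q(x)$ and the enlarged families of balls. For every $v$, let $H(v)$ be the smallest scale that is at least $h(v)$, and build the \emph{personal directory}
\[
\bigl(v,\ X(v),\ h(v)-\psi_{H(v)}\bigr).
\]
A holder $x$ has $v\in I(x)\cap Q(x)$, so each vertex stores $\Ot(s)$ records of these directories.
\end{enumerate}
Level $0$ uses the color assignment, and level $1$ uses the sets $X(1,w)$ above. All tables have $\Ot(s)$ words.

For the destination $v$, write $H=H(v)$ and $\psi=\psi_H$, and let $w\in W$ attain the maximum defining $\psi(v)$. Note that $H\le\frac54y_1$. The label of $v$ also contains $\psi(v)$, the identifier of $w$, and the tree label of $v$ in $T'(w)$ if $v$ lies in this tree.

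\paragraph{Routing and stretch analysis.}
The source adds $-\psi$ to $F$ when it computes $m$. As before, we normalize $m=1$, so that $d\ge1$ and $D=d+(d-1)/6$. The source uses the first of the following cases that applies.

\emph{Case 1: $g_0\ge3$.} Visit level $0$, and on failure visit level $1$. A success at level $0$ has cost $r_0\le\frac32$. On failure, \eqref{e-fail} gives $r_0+g_0\le3+\xi$, and hence $r_1\le r_0\le\xi$. The cost is then $r_0+r_1+g_0\le3+2\xi$. Both costs are at most $\Gamma=3+\frac52\xi$, so the route has length at most $9d$ by Lemma~\ref{L-cost}.

\emph{Case 2: $\psi(v)>1$ and $u$ lies in $T'(w)$.} Here $d(v,w)=h^H(w)-\psi(v)<\min\{h(w),H\}-1$. So $v$ also lies in $T'(w)$, and we route in this tree. Since Case~1 does not apply, \eqref{e-y0} gives $y_1<d+3$, and therefore $H<\frac54(d+3)\le4d+1$. The route has length at most
\[
d(u,w)+d(w,v)\le d+2(H-1)\le9d .
\]

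\emph{Case 3: otherwise.} We first observe that $\psi(v)\le d$. This is clear if $\psi(v)\le1$. If instead $u$ is outside $T'(w)$, then $h^H(w)\le d(u,w)$, so $\psi(v)\le d(u,w)-d(v,w)\le d$.

The message goes to a vertex $x\in X(v)\cap N_{-\psi}(u)$ and makes a lookup in the personal directory of $v$. Let $r=d(u,x)$. Lemma~\ref{L-ball}(ii) gives $r\le3$, and~\eqref{e-m} gives
\[
\psi(x)\le\psi(v)+2(1-r)\le d+2-2r .
\]
On success, Lemma~\ref{L-lookup} bounds the length of the route by $2r+D\le9d$.
On failure, the same lemma gives $y_1-\psi(x)\le r+D$, and so $r+y_1\le D+d+2$. The message then makes the level-$1$ lookup at $x$, which is possible because $X(v)\subseteq X(1,p_1(v))$. The whole route has length at most
\[
D+2(r+y_1)\le3D+2d+4=5d+\frac{d-1}2+4\le9d .
\]
This completes the proof of Theorem~\ref{T-small}.\qed

\section{Discussion}\label{S-disc}

For every $k$, either randomized routing or average storage alone is enough for stretch exactly $2k-1$. For $k\le5$, neither is needed. Our proofs leave the following case unresolved.

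\begin{problem}
For $k\ge6$, can deterministic routing achieve stretch exactly $2k-1$ with $\Ot(n^{1/k})$ words at every vertex?
\end{problem}

By Lemma~\ref{L-nested}, it would suffice to find a hierarchy and a nested assignment with $\Ot(s)$ records per vertex. The difficulty is that destinations with a common pivot at an intermediate level may have many different top pivots. Lemma~\ref{L-interval} avoids this only because a destination determines its own top pivot.

\end{document}
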